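\documentclass[reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{intthm}{Theorem}
\renewcommand{\theintthm}{\Alph{intthm}}

\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{constr}[lem]{Construction}
\newtheorem{disc}[lem]{Remark}
\newtheorem{fact}[lem]{Fact}
\newtheorem{para}[lem]{}
\newtheorem*{convention*}{Convention}

\newcommand{\catd}{\mathcal{D}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\fd}{\operatorname{fd}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\height}{\operatorname{ht}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\spec}{\operatorname{Spec}}
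\newcommand{\shift}{\mathsf{\Sigma}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\xra}{\xrightarrow}
\newcommand{\vf}{\varphi}
\newcommand{\power}[2]{#1[\![#2]\!]}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\numberwithin{equation}{lem}

\begin{document}

\title[Lech's Inequality and Finite Flat Dimension]
{Lech's Inequality Fails for Homomorphisms of Finite Flat Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hilbert--Samuel multiplicity can drop along a local ring
homomorphism of finite flat dimension, even between complete domains.
In our examples the source is a normal complete intersection of dimension eight
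and arbitrarily large multiplicity, while the multiplicity of the target stays bounded.
It follows that the generalization of Lech's conjecture to modules of finite
projective dimension is false for quotients by prime ideals, in every characteristic.
The main step is to construct a subring of finite colength in a power series ring
that has finite projective dimension over a singular complete intersection.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

\begin{convention*}
All rings are commutative and noetherian, and $k$ is an infinite field of arbitrary
characteristic. The Hilbert--Samuel multiplicity of a finitely generated module $M\neq 0$
over a local ring, computed in dimension $\dim(M)$, is denoted $e(M)$.
\end{convention*}

In 1960, Lech~\cite{lech} conjectured that $e(R)\leq e(S)$ for every flat local
homomorphism $R\to S$. Ma proved this in dimension three for rings containing
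a field~\cite{ma:three} and for standard graded $R$ over a perfect field~\cite{ma:ulrich}.
A proof of the general case is given in the recent preprint~\cite{openai}.

Many theorems about flat local homomorphisms need only the finiteness of the flat dimension.
For instance, the regular, complete intersection, Gorenstein, and Cohen--Macaulay properties
all descend under this weaker hypothesis; see~\cite{apassov,afhalperin,afherzog}.
Furthermore, the Cohen factorizations of Avramov, Foxby, and Herzog~\cite{afherzog}
convert Lech's inequality into an inequality $e(R')\leq e(R'/I)$ for certain ideals $I$
of finite projective dimension. This leads to the generalized form of Lech's conjecture,
for which we refer to Ma~\cite[Chapter~V]{ma:thesis}:
\begin{equation}\label{eqGL}\tag{$*$}
\text{does one have $e(R)\leq e(M)$ whenever $M\neq 0$ and $\pd_R(M)<\infty$?}
\end{equation}
The cyclic case of~\eqref{eqGL} amounts to Lech's inequality for homomorphisms of
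finite flat dimension. The answer is affirmative for graded modules over standard graded rings,
by a computation with Hilbert series. Positive results for modules of finite length and for
perfect modules are due to Iyengar, Ma, and Walker~\cite{imw}; see also Remark~\ref{discCM}.

Our main result shows that, when flatness is relaxed to finite flat dimension,
$e(R)$ is not bounded by any function of $e(S)$ and the dimensions of the two rings.
It is proved in~\ref{proofA}.

\begin{intthm}\label{thmA}
There is an integer $c$ such that, for each sufficiently large prime number $N$,
there is a module-finite local homomorphism $R\to S$ of complete local domains with
coefficient field $k$ satisfying the following conditions:
\begin{enumerate}[\rm(1)]
\item\label{thmA1}
$R$ is a normal complete intersection of dimension $8$ and codimension $2$,
\item\label{thmA2}
$\dim(S)=3$, $\depth(S)=2$, and $\fd_R(S)=6$,
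\item\label{thmA3}
$e(R)\geq N$ and $e(S)\leq c$.
\end{enumerate}
\end{intthm}

Factoring these maps, we obtain a negative answer to~\eqref{eqGL} for quotients
by prime ideals; see~\ref{proofB}.

\begin{intthm}\label{thmB}
There are integers $c$ and $d$ such that, for each $N\geq 1$, there exist a normal local
complete intersection $R'$ of dimension $d$ and codimension $2$, with coefficient field $k$,
and a prime ideal $\fp\subset R'$ with
$$\pd_{R'}(R'/\fp)=\height(\fp)+1,\qquad e(R')\geq N,\qquad e(R'/\fp)\leq c.$$
\end{intthm}

All of these examples are obtained from a single algebra by flat base change.
This algebra is described in the next result, which we prove in~\ref{proofC}.

\begin{intthm}\label{thmC}
Consider the seven-dimensional complete intersection
$$A=\frac{\power k{x_1,x_2,x_3,a_1,a_2,a_3,b_1,b_2,b_3}}
{(a_1x_1+a_2x_2+a_3x_3,\ b_1x_1+b_2x_2+b_3x_3)}.$$
There exist a module-finite local $k$-algebra homomorphism $A\to W=\power k{\tau,\upsilon}$
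and an $A$-subalgebra $B\subset W$ of finite colength such that $\pd_A(B)=6$ and
the images of $x_1,x_2$ form a system of parameters for $B$.
\end{intthm}

The point is that the ideal $(x_1,x_2)A$ has height one, whereas $(x_1,x_2)B$ has height two.
Because of this, adjoining $N$th roots of $x_1$ and $x_2$ makes the multiplicity of $A$ grow
with $N$ and leaves that of $B$ bounded.

Such behavior is excluded by the dimension inequality conjectured by
Peskine and Szpiro~\cite{ps}. The work closest to ours is Ma's recent counterexample to
that conjecture~\cite{ma:ps}, which is a one-dimensional module of depth zero over a
ring with two components, built from the example of Dutta, Hochster, and McLaughlin~\cite{dhm}.
See also KC's study~\cite{kc} of modules with unbalanced support.
Our construction starts from the extension theorem for perfect complexes of
Thomason and Trobaugh~\cite{tt}. The idea of using that theorem to produce modules of finite
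projective dimension is due to Roberts and Srinivas~\cite{rs}.
To go from a complex to a torsion-free module, and from there to a domain,
we use a twisting operation that is developed in Section~\ref{sec3}.
It is applied twice in Section~\ref{sec4}, and the multiplicities are estimated in Section~\ref{sec5}.

\section{Background}\label{sec2}

Here we record the known results on which the proofs depend.

\subsection*{Multiplicities}

\begin{fact}\label{factmult}
Let $(R,\n)$ be a local ring.
\begin{enumerate}[(a)]
\item\label{factmult1}
If $\fq$ is generated by a system of parameters for $R$, then $e(R)\leq\len(R/\fq)$;
see~\cite[\S14]{matsumura}.
\item\label{factmult2}
If $R$ is regular and $0\neq h\in\n^N$ with $N\geq 1$, then $e(R/hR)\geq N$.
\item\label{factmult3}
If $R$ is a complete domain, then $e(R_{\fp})\leq e(R)$ for each prime ideal $\fp$;
this is a special case of a theorem of Nagata~\cite[(40.1)]{nagata}.
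\end{enumerate}
\end{fact}

\subsection*{Perfect Complexes}

\begin{defn}
Complexes are indexed homologically, $\shift$ denotes the shift, and $\catd(R)$ is the derived
category of a ring $R$. A complex over a local ring is \emph{perfect} when it is isomorphic in
the derived category to a bounded complex of finite rank free modules. A complex of sheaves on a
scheme $U$ is perfect when it has this form locally, and $K_0(U)$ is the Grothendieck group of
such complexes.
\end{defn}

A finitely generated module is perfect as a complex precisely when its projective dimension is finite.
If two terms of an exact triangle are perfect, then so is the third.

\begin{fact}\label{factTT}
Let $U$ be an open subscheme of a noetherian scheme $Z$. A perfect complex on $U$ is isomorphic, in the
derived category, to the restriction of a perfect complex on $Z$ if and only if its class
lies in the image of $K_0(Z)\to K_0(U)$; see~\cite[Key Proposition~5.2.2]{tt}.
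\end{fact}

\begin{fact}\label{factKos}
Let $(R,\n)$ be a Gorenstein local ring with system of parameters $t_1,\ldots,t_d$,
and set $U=\spec(R)\smallsetminus\{\n\}$. Let $K_n$ be the Koszul complex on
$t_1^n,\ldots,t_d^n$. It is a free resolution of the finite length module $P_n=R/(t_1^n,\ldots,t_d^n)$.
Set $J_n=\shift^{-1}(K_n/R)$, so there is an exact triangle $J_n\to R\to K_n\to\shift J_n$,
and $J_n\to R$ restricts to an isomorphism on $U$. The next statements come from the
usual descriptions of local cohomology and \v Cech cohomology as direct limits of Koszul cohomology.
\begin{enumerate}[(a)]
\item\label{factKos1}
The module $\varinjlim P_n\cong\HH^d_{\n}(R)$ is an injective hull of $R/\n$.
\item\label{factKos2}
If $Y$ is a complex whose total homology has finite length, then the natural map
$\varinjlim\Hom_R(K_n,Y)\to Y$ is a quasiisomorphism. Hence, each element of $\HH_i(Y)$
is in the image of the map induced by some morphism $\shift^iP_n\to Y$ in $\catd(R)$.
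\item\label{factKos3}
If $F$ is a bounded complex of finite rank free modules and $D$ is a module, then
the complex $\varinjlim\Hom_R(J_n\otimes_RF,D)$ computes the hypercohomology of
$\Hom_R(F,D)$ on $U$. Hence, each morphism $F|_U\to D|_U$ in the derived category of $U$ is the
restriction of some morphism $J_n\otimes_RF\to D$.
\end{enumerate}
\end{fact}

\section{Twisting Modules along Complete Intersection Curves}\label{sec3}

From now on, $(A,\m)$ is the ring from Theorem~\ref{thmC}. We regard
$$X=(x_1,x_2,x_3,a_1,a_2,a_3,b_1,b_2,b_3)$$
as a column vector, we write $\be_1,\ldots,\be_9$ for the standard basis vectors, and we set
$$f_a=a_1x_1+a_2x_2+a_3x_3,\qquad f_b=b_1x_1+b_2x_2+b_3x_3.$$
These quadrics are irreducible and not proportional, so they form a regular sequence.
Note that a local $k$-algebra homomorphism from $A$ to a complete local ring is determined
by the image of $X$.

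In this section we construct complete intersection curves in $\spec(A)$ whose equations have
arbitrarily high order, and we attach an exact functor to each of them.

\begin{defn}\label{defbranch}
Let $i\in\{1,2\}$. A \emph{branch along $x_i$} is an ideal $\ft\subset A$, generated by a regular sequence,
with the following properties:
\begin{enumerate}[(1)]
\item
$T=A/\ft$ is a one-dimensional domain with normalization $\Lambda=\power k\tau$, and
\item
the image of $X$ in $\Lambda^9$ is $x_i\bp$, where $\bp\in\Lambda^9$ and $\bp\equiv\be_i\pmod\tau$.
\end{enumerate}
In this situation, $\Lambda$ is a finite free module over $\power k{x_i}$, the $i$th entry of $\bp$ is $1$,
and $f_a(\bp)=0=f_b(\bp)$.
\end{defn}

\begin{lem}\label{lembranch}
For $i=1,2$ and for each $q\geq 1$, there is a branch $\ft\subseteq\m^q$ along $x_i$.
\end{lem}

\begin{proof}
Interchanging the subscripts $1$ and $2$ defines an automorphism of $A$, so we assume that $i=1$. Set
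$$z_1=a_2-x_2,\quad z_2=a_3,\quad z_3=a_1+x_3,\quad z_4=b_3-x_3,\quad z_5=b_2,\quad z_6=b_1.$$
In the coordinates $x_1,x_2,x_3,z_1,\ldots,z_6$ we have
$$f_a=x_2^2-x_1x_3+z_1x_2+z_2x_3+z_3x_1,\qquad f_b=x_3^2+z_4x_3+z_5x_2+z_6x_1.$$
Choose odd primes $q\leq n_1<\cdots<n_6$, let $n$ be their product, and set
$$\ft=(z_1^{n_1}-x_1^{n_1+1},\ldots,z_6^{n_6}-x_1^{n_6+1})A\subseteq\m^q,\qquad T=A/\ft.$$
The ring $T/x_1T$ is defined by eight forms in eight variables, of degrees $2,2,n_1,\ldots,n_6$,
with no nontrivial common zero. So it has length $4n$. As $A$ is Cohen--Macaulay, the six
generators of $\ft$ followed by $x_1$ form a regular sequence, and $T$ is free of rank $4n$ over $\power k{x_1}$.

Let $K$ be a residue field of the artinian ring $T[1/x_1]$. It is an extension of $k(\!(x_1)\!)$
of degree at most $4n$. Let $\nu$ be the valuation on $K$ that extends the $x_1$-adic one, with $\nu(x_1)=1$.
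In $K$, set $\zeta_j=z_j/x_1$ and $\xi_j=x_j/x_1$. Then $\nu(\zeta_j)=1/n_j$, and
\begin{align}
\xi_2^2-\xi_3+\zeta_1\xi_2+\zeta_2\xi_3+\zeta_3&=0\label{eqxi2}\\
\xi_3^2+\zeta_4\xi_3+\zeta_5\xi_2+\zeta_6&=0.\label{eqxi3}
\end{align}
If $\min\{\nu(\xi_2),\nu(\xi_3)\}$ were negative, then in one of these equations the square
would be the only term of least value. So $\nu(\xi_2),\nu(\xi_3)\geq 0$.
Now~\eqref{eqxi3} gives $\nu(\xi_3)>0$, and then~\eqref{eqxi2} gives $\nu(\xi_2)>0$.

It follows that the two middle terms of~\eqref{eqxi3} have value greater than $\nu(\zeta_6)$,
so $\nu(\xi_3)=1/(2n_6)$. The last three terms of~\eqref{eqxi2} have value greater than this,
so $\nu(\xi_2)=1/(4n_6)$. Thus the value group of $K$ contains
$1/n_1,\ldots,1/n_5,1/(4n_6)$, and hence it contains $1/(4n)$.
We conclude that $K$ is totally ramified of degree $4n$ over $k(\!(x_1)\!)$, so $K=T[1/x_1]$.
Therefore $T$ is a domain. Its normalization is the valuation ring of $K$, which is a complete
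discrete valuation ring with coefficient field $k$. Finally, the $\zeta_j$ and $\xi_2,\xi_3$ have
positive value, so $\bp=X/x_1$ is congruent to $\be_1$ modulo the maximal ideal.
\end{proof}

\begin{constr}\label{constrtwist}
Let $\Lambda$ be a ring, and let
$$\bp=(1,\xi_2,\xi_3,\alpha_1,\alpha_2,\alpha_3,\beta_1,\beta_2,\beta_3)\in\Lambda^9$$
satisfy $f_a(\bp)=0=f_b(\bp)$. Let $g_{\bp}$ be the $9\times 9$ matrix over $\Lambda$ such that the
entries of $X'=g_{\bp}X$ are the following, where $j=2,3$:
\begin{gather*}
x_1'=x_1,\qquad x_j'=x_j+\xi_jx_1,\qquad a_j'=a_j+\alpha_jx_1,\qquad b_j'=b_j+\beta_jx_1,\\
a_1'=a_1+\alpha_1x_1-\sum_{j=2}^3(\xi_ja_j+\alpha_jx_j),\qquad
b_1'=b_1+\beta_1x_1-\sum_{j=2}^3(\xi_jb_j+\beta_jx_j).
\end{gather*}
This matrix is unipotent, and $g_{\bp}\be_1=\bp$. Expanding, one finds that
$$f_a(g_{\bp}X)=f_a(X)+f_a(\bp)x_1^2=f_a(X),$$
and likewise for $f_b$.

Now let $\ft$ be a branch along $x_i$, with $\Lambda$ and $\bp$ as in Definition~\ref{defbranch}.
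The \emph{matrix of $\ft$} is $g=g_{\bp}$ when $i=1$. When $i=2$, it is the matrix $g$ given by the
same formulas with the subscripts $1$ and $2$ interchanged. In both cases $g\be_i=\bp$,
the matrix $g$ is congruent to the identity modulo $\tau$,
and the substitution $X\mapsto gX$ fixes $x_i$, $f_a$, and $f_b$.

The ring $A_\Lambda=A\otimes_{\power k{x_i}}\Lambda$ is the power series ring over $\Lambda$ in
the eight variables other than $x_i$, modulo $(f_a,f_b)$. So $X\mapsto gX$ defines a
$\Lambda$-algebra automorphism of $A_\Lambda$, with inverse $X\mapsto g^{-1}X$.
Let $\iota\colon A\to A_\Lambda$ be the natural map followed by this automorphism.
The \emph{twist} of an $A$-module $M$ is the $A_\Lambda$-module
$$M^g=M\otimes_{\power k{x_i}}\Lambda,$$
regarded as an $A$-module through $\iota$. If $M$ is an $A$-algebra with structure map $\theta$,
then $M^g$ is an $A$-algebra whose structure map sends $X$ to $g\,\theta(X)$.
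\end{constr}

\begin{lem}\label{lemtwist}
Let $g$ be the matrix of a branch.
\begin{enumerate}[\rm(a)]
\item\label{lemtwist1}
The functor $(-)^g$ is exact. It preserves finitely generated modules and perfect complexes.
\item\label{lemtwist2}
For each $A$-module $M$ and each $n\geq 0$, one has $(\m^nM)^g=\m^n(M^g)$.
\end{enumerate}
\end{lem}

\begin{proof}
\eqref{lemtwist1}
Exactness holds because $\Lambda$ is free over $\power k{x_i}$. The natural map $A\to A_\Lambda$
is finite and free, and $\iota$ differs from it by an automorphism of the target.
So $A^g$ is a free $A$-module of finite rank, and the other two assertions follow.

\eqref{lemtwist2}
As $g$ is invertible, the entries of $gX$ and those of $X$ generate the same ideal of $A_\Lambda$.
Each side of the desired equality is the product of $M^g$ with the $n$th power of this ideal.
\end{proof}

We next twist a plane. The resulting surface is swept out by complete intersection curves.

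\begin{lem}\label{lemplane}
Set $D=A/(x_3,a_1,a_2,a_3,b_1,b_2,b_3)=\power k{x_1,x_2}$. Let $\ft$ be a branch along $x_1$,
with matrix $g$ and with $T\subseteq\Lambda=\power k\tau$ as in Definition~\ref{defbranch}.
Write $\sigma=x_2\otimes 1\in D^g$, so that
$$V:=D^g=\power\Lambda\sigma=\power k{\tau,\sigma},$$
and let $\theta\colon A\to V$ be the structure map.
\begin{enumerate}[\rm(a)]
\item\label{lemplane1}
One has $\theta(x_1)=x_1\in\Lambda$ and $\theta(X)\equiv\sigma\be_2\pmod\tau$, and
$$\m V=(x_1,\sigma)V=(\theta(x_1),\theta(x_2))V.$$
\item\label{lemplane2}
For each $s\in k$, the induced map $A\to V/(\sigma-sx_1)=\Lambda$ has image $T$, and its kernel is
the image of $\ft$ under an automorphism of $A$.
\end{enumerate}
\end{lem}

\begin{proof}
\eqref{lemplane1}
By construction, $\theta(X)=g(x_1\be_1+\sigma\be_2)$. In particular, $\theta(x_1)=x_1$ and
$\theta(x_2)=\sigma+\xi_2x_1$, and all entries of $\theta(X)$ lie in $(x_1,\sigma)V$.
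The congruence holds because $x_1\in\tau\Lambda$ and $g$ is the identity modulo $\tau$.

\eqref{lemplane2}
The vector $\be_1+s\be_2\in k^9$ is a zero of $f_a$ and $f_b$. So the matrix $h=g_{\be_1+s\be_2}$,
which has entries in $k$, defines an automorphism $\gamma$ of $A$ with $\gamma(X)=hX$.
The formulas in Construction~\ref{constrtwist} give
$$g(\be_1+s\be_2)=\bp+s(\be_2-\alpha_2\be_4-\beta_2\be_7)=h\bp.$$
Thus the map in question sends $X$ to $h(x_1\bp)$. In other words, it is the composition
$A\xra\gamma A\to T\subseteq\Lambda$.
\end{proof}

\section{Domains of Finite Projective Dimension}\label{sec4}

This section contains the proof of Theorem~\ref{thmC}. We construct in turn a perfect complex,
a torsion-free module, and a ring. The first step follows the method of Roberts and Srinivas~\cite{rs}:
extend a complex from the punctured spectrum, then remove unwanted homology
with quotients by regular sequences.

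\begin{lem}\label{lemcone}
Let $(R,\n)$ be a Gorenstein local ring, and let $C$ be a finitely generated $R$-module such that
$\pd_{R_\fp}(C_\fp)<\infty$ for all primes $\fp\neq\n$. Let $x\in\n$ be $C$-regular, and set $D=C/xC$.
Then there is a homomorphism $\vf\colon D\to L$ such that $L$ has finite length and $\Cone(\vf)$ is perfect.
\end{lem}

\begin{proof}
We use the notation of Fact~\ref{factKos}. Call a morphism $\psi\colon D\to Y$ in $\catd(R)$
\emph{admissible} if its cone is perfect and the total homology of $Y$ has finite length.
We need an admissible morphism such that $\HH_i(Y)=0$ for all $i\neq 0$.

Step 1: an admissible morphism exists.
The complex $C|_U$ is perfect, and $D|_U$ is the cone of an endomorphism of it.
So $D|_U$ is perfect, and its class in $K_0(U)$ is zero.
Facts~\ref{factTT} and~\ref{factKos}\eqref{factKos3} yield a perfect $R$-complex $F$ and a morphism $F\to D$
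that is an isomorphism on $U$. The natural morphism from $D$ to the cone of $F\to D$ is admissible.

Step 2: removing homology in positive degrees.
Let $\psi\colon D\to Y$ be admissible, and suppose that the top nonzero homology of $Y$ is in degree $s>0$.
By Fact~\ref{factKos}\eqref{factKos1}, we can embed $\HH_s(Y)$ in an injective module
$I=\varinjlim P_n^{\oplus r}$. Since $I$ is injective, this embedding is induced by a morphism $Y\to\shift^sI$,
and $\Hom_{\catd(R)}(D,\shift^sI)=0$. Both $Y$ and $D$ have resolutions by finite rank free modules, so the
functors $\Hom_{\catd(R)}(Y,\shift^s-)$ and $\Hom_{\catd(R)}(D,\shift^s-)$ commute with direct limits of modules.
Hence, for $n\gg 0$ there is a morphism $\eta\colon Y\to\shift^sP_n^{\oplus r}$ such that
$\HH_s(\eta)$ is injective and $\eta\psi=0$. Form an exact triangle
$$Y'\to Y\xra\eta\shift^sP_n^{\oplus r}\to\shift Y'.$$
Then $\HH_i(Y')=0$ for $i\geq s$, and $\psi$ lifts to a morphism $D\to Y'$.
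As $P_n$ is perfect and has finite length, the octahedral axiom shows that this lift is admissible.
After finitely many repetitions, we have $\HH_i(Y)=0$ for all $i>0$.

Step 3: removing homology in negative degrees.
Suppose that the bottom nonzero homology of $Y$ is in degree $j<0$.
Fact~\ref{factKos}\eqref{factKos2} yields a finite direct sum $P$ of modules of the form $P_n$
and a morphism $\shift^jP\to Y$ that is surjective on $\HH_j$. Let $Y'$ be its cone.
The composition $D\to Y\to Y'$ is admissible, and $\HH_i(Y')=0$ unless $j<i\leq 0$.
Finitely many repetitions finish the proof.
\end{proof}

If the map $\vf$ were surjective, then its kernel would be a submodule of $D$ of finite projective dimension.
In the next proof we make it surjective after a twist, by allowing poles along the curves from
Lemma~\ref{lemplane}\eqref{lemplane2}.

\begin{prop}\label{propmodule}
There is a branch along $x_1$ such that the algebra $V$ from Lemma~\ref{lemplane} has an $A$-submodule $M$
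with $\pd_A(M)<\infty$ and
$$\m^{2r}V\subseteq M\subseteq\m^rV$$
for some $r\geq 1$.
\end{prop}

\begin{proof}
Let $\mathfrak b\subset\power kX$ be the ideal generated by the six variables $a_j,b_j$, and set
$C=A/\mathfrak bA=\power k{x_1,x_2,x_3}$. A nonmaximal prime $\fp$ in the support of $C$ omits some $x_i$.
Once $x_i$ is inverted, $\mathfrak b$ is generated by $f_a$, $f_b$, and the four variables $a_j,b_j$ with $j\neq i$.
So $C_\fp$ is the quotient of $A_\fp$ by a regular sequence.
Thus Lemma~\ref{lemcone} applies to $D=C/x_3C$, and it yields a map $\vf\colon D\to L$ with perfect cone
and an integer $q\geq 1$ such that $\m^qL=0$.

Use Lemma~\ref{lembranch} to choose a branch $\ft\subseteq\m^q$ along $x_1$, and adopt the notation of
Lemma~\ref{lemplane}. By Lemma~\ref{lemtwist}, the map $\vf^g\colon V\to L^g$ has perfect cone,
the module $L^g$ is finitely generated, and
\begin{equation}\label{eqkill}
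\m^qL^g=0.
\end{equation}
Since $\Lambda/T$ has finite length, there is an integer $h\geq q$ with $x_1^h\Lambda\subseteq x_1^qT$.
Choose generators $\lambda_1,\ldots,\lambda_r$ of the $A$-module $L^g$, with repetitions if necessary,
such that $r\geq h+q$. Choose distinct elements $s_1,\ldots,s_r\in k$, and set
$$\pi_l=\sigma-s_lx_1,\qquad\pi=\pi_1\cdots\pi_r,\qquad\ft_l=\theta^{-1}(\pi_lV).$$
The $\pi_l$ are pairwise nonassociate primes of $V$, and none of them divides $x_1$.
By Lemma~\ref{lemplane}\eqref{lemplane2}, each $\ft_l$ is generated by a regular sequence and is contained in $\m^q$.

In the field of fractions of $V$, consider the $A$-submodule
$$E=V+\sum_{l=1}^r\theta(A)\epsilon_l\qquad\text{where}\qquad\epsilon_l=x_1^q/\pi_l.$$
For $y_1,\ldots,y_r\in A$, localization at the primes $\pi_lV$ shows that
$\sum_l\theta(y_l)\epsilon_l\in V$ if and only if $y_l\in\ft_l$ for all $l$. Therefore
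$E/V\cong\bigoplus_lA/\ft_l$, and this module has finite projective dimension.

We claim that the formula
$$\psi\Bigl(w+\sum_l\theta(y_l)\epsilon_l\Bigr)=\vf^g(w)+\sum_ly_l\lambda_l\qquad(w\in V,\ y_l\in A)$$
gives a well-defined $A$-linear map $\psi\colon E\to L^g$. Suppose that $w+\sum_l\theta(y_l)\epsilon_l=0$.
Then $y_l\in\ft_l\subseteq\m^q$ for all $l$, so $\theta(y_l)/\pi_l\in V$ and
$$w=-x_1^q\sum_l\theta(y_l)/\pi_l\in\m^qV.$$
By~\eqref{eqkill}, the elements $\vf^g(w)$ and $y_l\lambda_l$ are all zero. This proves the claim.

The map $\psi$ extends $\vf^g$, so there is an exact sequence of complexes
$$0\to\Cone(\vf^g)\to\Cone(\psi)\to\shift(E/V)\to 0.$$
Hence $\Cone(\psi)$ is perfect. Also $\psi$ is surjective, so $\Cone(\psi)\simeq\shift\Ker(\psi)$.
It follows that the module $M=\pi\Ker(\psi)\cong\Ker(\psi)$ has finite projective dimension over $A$.

It remains to verify the two containments. Recall that $\m V=(x_1,\sigma)V$.
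The elements $\pi$ and $\pi\epsilon_l=x_1^q\pi/\pi_l$ lie in $\m^rV$, so $M\subseteq\pi E\subseteq\m^rV$.
For the other containment, note that $\theta(A)$ has image $T$ in $V/\pi_lV=\Lambda$.
With the choice of $h$, this gives
$$\m^hV\subseteq x_1^hV+\pi_lV\subseteq x_1^q\theta(A)+\pi_lV\subseteq\pi_lE.$$
Thus $(\pi/\pi_l)\m^hV\subseteq\pi E$ for each $l$. By Lagrange interpolation, the $k$-span of the
elements $\pi/\pi_l$ contains all monomials of degree $r-1$ in $x_1$ and $\sigma$.
So $\m^{h+r-1}V\subseteq\pi E$. From~\eqref{eqkill} we have $\m^qE\subseteq\Ker(\psi)$, and therefore
$\m^{2r}V\subseteq\m^{q+h+r-1}V\subseteq M$.
\end{proof}

The module $M$ is closed under multiplication, but it has no identity element.
A second twist allows us to adjoin one while keeping the projective dimension finite.

\begin{para}[Proof of Theorem~\ref{thmC}]\label{proofC}
Let $\theta\colon A\to V=\power k{\tau,\sigma}$ and $M$ and $r$ be as in Proposition~\ref{propmodule},
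and set $y_i=\theta(x_i)$ for $i=1,2$. Lemma~\ref{lemplane}\eqref{lemplane1} shows that
\begin{equation}\label{eqV}
V=\power k{\tau,y_2},\qquad y_1\in\tau V,\qquad\theta(X)\equiv y_2\be_2\pmod\tau,\qquad\m V=(y_1,y_2)V.
\end{equation}
By Lemma~\ref{lembranch}, there is a branch $\ft'\subseteq\m^{2r+1}$ along $x_2$.
Let $\Lambda'=\power k\upsilon$ be the normalization of $T'=A/\ft'$, let $x_2\bp'$ be the image of $X$
in $(\Lambda')^9$, and let $g'$ be the matrix of $\ft'$. Set
$$W=V^{g'}=V\otimes_{\power k{x_2}}\Lambda'=\power k{\tau,\upsilon}.$$
In this ring, $y_2\in V$ is identified with $x_2\in\Lambda'$. The structure map $\rho\colon A\to W$
is module-finite by Lemma~\ref{lemtwist}\eqref{lemtwist1}, and $\rho(X)=g'\theta(X)$.
In particular, we have $\rho(x_2)=y_2$ and $\rho(x_1)\in y_1+y_2W$. Hence
$$\fa:=\m W=(y_1,y_2)W=(\rho(x_1),\rho(x_2))W.$$
Modulo $\tau$, we have $\rho(X)\equiv g'(x_2\be_2)=x_2\bp'$ by~\eqref{eqV}. That is, the induced map
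$A\to W/\tau W=\Lambda'$ is the natural map $A\to T'\subseteq\Lambda'$, so
\begin{equation}\label{eqker}
\rho^{-1}(\tau W)=\ft'.
\end{equation}
By Lemma~\ref{lemtwist}, the $A$-submodule $M'=M^{g'}\subseteq W$ has finite projective dimension, and
\begin{equation}\label{eqsandwich}
\fa^{2r}\subseteq M'\subseteq\fa^r.
\end{equation}

Consider the $A$-submodule
$$B=\rho(A)+\tau M'\subseteq W.$$
From~\eqref{eqsandwich} we have $(\tau M')(\tau M')\subseteq\tau\fa^{2r}\subseteq\tau M'$,
so $B$ is an $A$-subalgebra of $W$.

We claim that $\rho(\ft')\subseteq\tau M'$. Let $t\in\ft'$. Since $\ft'\subseteq\m^{2r+1}$, we can write
$$\rho(t)=wy_2^{2r+1}+y_1w'\qquad\text{with $w\in W$ and $w'\in\fa^{2r}$.}$$
The prime $\tau$ divides $\rho(t)$ and $y_1$, and it does not divide $y_2$. So it divides $w$.
Thus $\rho(t)\in\tau\fa^{2r}\subseteq\tau M'$, as claimed.

The claim and~\eqref{eqker} show that $\rho^{-1}(\tau M')=\ft'$ and $B\cap\tau W=\tau M'$.
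So there is an exact sequence of $A$-modules
$$0\to M'\xra\tau B\to A/\ft'\to 0.$$
The outer terms have finite projective dimension, hence so does $B$.
There is also an exact sequence
$$0\to W/M'\xra\tau W/B\to\Lambda'/T'\to 0$$
which, with~\eqref{eqsandwich}, shows that $W/B$ is nonzero and has finite length.
Since $\depth_A(W)=2$, it follows that $\depth_A(B)=1$, and the Auslander--Buchsbaum formula gives $\pd_A(B)=6$.

Finally, $W$ is module-finite over $B$, and $B$ is module-finite over $A$.
So $B$ is a two-dimensional complete local domain with coefficient field $k$.
The ideal $(\rho(x_1),\rho(x_2))W=\m W$ has finite colength, so $\rho(x_1),\rho(x_2)$
is a system of parameters for $W$, and hence for $B$.
\qed
\end{para}

\section{Proofs of Theorems~\ref{thmA} and~\ref{thmB}}\label{sec5}

\begin{para}[Proof of Theorem~\ref{thmA}]\label{proofA}
Let $\rho\colon A\to B\subset W$ be as in Theorem~\ref{thmC}, and set
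$$c=\len(B/(x_1,x_2)B).$$
The elements $\rho(x_1),\rho(x_2)$ form a system of parameters for the unique factorization domain $W$,
so they have no common factor. For $i=1,2$, choose a prime factor $\varpi_i$ of $\rho(x_i)$,
and let $m_i$ be its exponent. Let $N$ be a prime number greater than $m_1$, $m_2$, and $\operatorname{char}(k)$. Set
$$R=\power Av[u_1,u_2]/(u_1^N+v^N-x_1,\ u_2^N+v^N-x_2),\qquad S=B\otimes_AR.$$
Then $R$ is free of rank $N^2$ over $\power Av$, and $S$ is free of rank $N^2$ over $\power Bv$.
In each case the closed fiber is $k[u_1,u_2]/(u_1^N,u_2^N)$.
So $R$ and $S$ are complete local rings with coefficient field $k$, and the map $R\to S$ is local and module-finite.

\eqref{thmA1}
Let $Q$ be the power series ring over $k$ in the ten variables $u_1,u_2,v,x_3,a_j,b_j$, and write
$x_i=u_i^N+v^N\in Q$ for $i=1,2$. Then $R=Q/(f_a,f_b)$, and $\dim(R)=\dim(\power Av)=8$.
So $R$ is a complete intersection of codimension $2$.

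Let $\fq\supseteq(f_a,f_b)$ be a prime of $Q$ such that $R_\fq$ is not regular. Then $\fq$ contains the
$2\times 2$ minors of the Jacobian matrix of $f_a,f_b$; see~\cite[Theorem~30.4]{matsumura}.
The minor for the variables $a_i,b_i$ is $x_i^2$, and the minor for the variables $u_1,x_3$ is
$Nu_1^{N-1}(a_1b_3-a_3b_1)$. So $\fq$ contains one of the ideals
$$(x_1,x_2,x_3,u_1)Q\qquad\text{or}\qquad(x_1,x_2,x_3,a_1b_3-a_3b_1)Q,$$
each of which has height $4$. Thus $\dim(R_\fq)\geq 2$. By Serre's criterion, the local ring $R$ is a normal domain.

\eqref{thmA2}
We have $\dim(B)=2$ and $\depth(B)=1$, so $\dim(S)=3$ and $\depth(S)=2$.
The map $A\to R$ is flat and local, so $\fd_R(S)=\pd_R(S)=\pd_A(B)=6$.

We now show that $S$ is a domain. Let $K$ be the common field of fractions of $B$ and $W$.
The $\varpi_1$-adic value of $\rho(x_1)$ is prime to $N$, so $K_1=K[u_1]/(u_1^N-\rho(x_1))$ is a field.
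Since $N$ and $\rho(x_1)$ are units in $W_{(\varpi_2)}$, the $\varpi_2$-adic valuation is unramified in $K_1$.
So $K_1$ has a valuation with value group $\mathbb Z$ for which $\rho(x_2)$ has value $m_2$.
This is prime to $N$, so $K_2=K_1[u_2]/(u_2^N-\rho(x_2))$ is a field. The ring
$$S/vS=B[u_1,u_2]/(u_1^N-\rho(x_1),\ u_2^N-\rho(x_2))$$
is free over $B$, so it embeds in $K_2$ and is a domain. As $v$ is a regular element in the maximal ideal of $S$,
it follows that $S$ is a domain.

\eqref{thmA3}
We have $S/(u_1,u_2,v)S\cong B/(x_1,x_2)B$ and $\dim(S)=3$.
So Fact~\ref{factmult}\eqref{factmult1} gives $e(S)\leq c$.

The prime $\fP=(u_1,u_2,v,x_3)Q$ contains $f_a$ and $f_b$. In $Q_\fP$ the element $a_3$ is a unit, and
$f_a\equiv a_3x_3\pmod{\fP^2}$. So $Q_\fP/(f_a)$ is a regular local ring, and $R_\fP$ is its quotient by
$$a_3f_b-b_3f_a=(a_3b_1-a_1b_3)x_1+(a_3b_2-a_2b_3)x_2\in\fP^N.$$
This element is nonzero in $Q_\fP/(f_a)$ because $f_a,f_b$ is a regular sequence.
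Parts~\eqref{factmult3} and~\eqref{factmult2} of Fact~\ref{factmult} now give $e(R)\geq e(R_\fP)\geq N$.
\qed
\end{para}

\begin{para}[Proof of Theorem~\ref{thmB}]\label{proofB}
We may enlarge $N$, so we assume that it is a prime as in~\ref{proofA}, and we keep the notation used there.
Let $w_1,\ldots,w_m$ generate the maximal ideal of $B$. These elements generate $B$ as an $A$-algebra,
so they generate $S$ as an $R$-algebra. Consider the Cohen factorization
$$R\to R'=\power R{Y_1,\ldots,Y_m}\to S,\qquad Y_j\mapsto w_j,$$
and let $\fp$ be the kernel of the second map. Then $\fp$ is prime and $e(R'/\fp)=e(S)\leq c$.
The ring $R'$ is a normal complete intersection of codimension $2$ with $e(R')=e(R)\geq N$,
and its dimension $d=8+m$ does not depend on $N$.

The $R'$-module $S\otimes_RR'=\power S{Y_1,\ldots,Y_m}$ has finite projective dimension, and $R'/\fp$ is its
quotient by the regular sequence $Y_1-w_1,\ldots,Y_m-w_m$. So $\pd_{R'}(R'/\fp)$ is finite, and it equals
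$d-\depth(S)=d-2$. Since $\height(\fp)=d-\dim(S)=d-3$, the proof is complete.
\qed
\end{para}

\begin{disc}
With the notation of~\ref{proofB}, the domain $B$ is a quotient of $A'=\power A{Y_1,\ldots,Y_m}$,
and the same argument shows that $\pd_{A'}(B)<\infty$. Its tensor product with $A'/(x_1,x_2,x_3)$
has finite length, while
$$\dim(B)+\dim(A'/(x_1,x_2,x_3))=2+(6+m)>7+m=\dim(A').$$
So the dimension inequality of Peskine and Szpiro, which was disproved for modules in~\cite{ma:ps},
fails even for prime ideals of finite projective dimension.
\end{disc}

\begin{disc}
In positive characteristic, the Hilbert--Kunz multiplicity satisfies
$e_{\mathrm{HK}}(R)\leq e_{\mathrm{HK}}(S)$ for flat local homomorphisms; see~\cite{hanes,kunz}.
This too fails for finite flat dimension. Indeed, for the rings in Theorem~\ref{thmA}, the
standard bounds~\cite{huneke} give $e_{\mathrm{HK}}(R)\geq e(R)/8!\geq N/8!$ and
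$e_{\mathrm{HK}}(S)\leq e(S)\leq c$.
\end{disc}

Our last remark shows that, in positive characteristic, the depth of $S$ in Theorem~\ref{thmA} cannot be increased.

\begin{disc}\label{discCM}
Let $R$ be a complete local domain of positive characteristic that is a complete intersection,
with algebraically closed residue field. Let $M\neq 0$ be a Cohen--Macaulay $R$-module of finite
projective dimension, and choose a system of parameters $\mathbf z$ for $M$ such that $e(M)=\len(M/\mathbf zM)$.
As $R$ is a complete intersection, this length equals the Dutta multiplicity of the minimal free resolution of
$M/\mathbf zM$; see~\cite{dutta} and the introduction of~\cite{imw}.
By the Dutta multiplicity bound of~\cite{openai}, it is at least $e(R)$. So~\eqref{eqGL} holds for $M$.

The examples in this paper do not decide~\eqref{eqGL} for Cohen--Macaulay modules over arbitrary local rings,
which is the setting of the length conjecture~\cite[Conjecture~1]{imw}.
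We also leave open whether the ring $S$ in Theorem~\ref{thmA} can be chosen to be normal.
\end{disc}

\end{document}
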